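# The Gersten Conjecture for Azumaya Algebras with Involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose $R$ is a regular local ring in which $2$ is invertible and $(A,\sigma)$ is an Azumaya algebra with involution, of either kind, over $R$. We prove that the Gersten–Witt complex of $(A,\sigma)$ is exact. The dimension of $R$ and the index of $A$ are arbitrary, and $R$ may be ramified of mixed characteristic. The proof shows that the connective $L$-theory of $A$ is a retract of a theory assembled from smooth projective $R$-schemes, for which we establish a vanishing theorem.

We deduce that an algebra with involution over the fraction field that extends in codimension $1$ extends over $R$ once hyperbolic forms are added.

## 1. Introduction

Suppose $R$ is a regular local ring in which $2$ is a unit, and write $K$ for its fraction field. An *Azumaya algebra with involution* over $R$ is an algebra $A$, Azumaya over its centre, together with an $R$-linear involution $\sigma$. The centre must be either $R$ or a quadratic étale $R$-algebra on which $\sigma$ acts nontrivially. For $\varepsilon=\pm1$, write $W_\varepsilon(A)$ for the Witt group of unimodular $\varepsilon$-hermitian forms over $(A,\sigma)$.

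First and Williams [FW20, FW24] classify algebras with involution up to étale-local isomorphism. They show that the result can differ from the one over fields when the involution of the centre has a proper nonempty fixed locus. The involutions considered here are all ordinary in their sense, so what remains is the classification over $R$ itself. Involutions are adjoint to hermitian forms, and one wants to know how far $W_\varepsilon(A)$ is governed by Witt groups over fields. These groups form the *Gersten–Witt complex*

$$0\to W_\varepsilon(A)\to W_\varepsilon(A_K)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}W_\varepsilon(A_{\kappa(\mathfrak p)})\to\bigoplus_{\operatorname{ht}\mathfrak p=2}W_\varepsilon(A_{\kappa(\mathfrak p)})\to\cdots\tag{1}$$

of [BW02, Gil07a, Gil09]; see also [BFP22, Fir21]. We suppress the usual twists by one-dimensional vector spaces. The Gersten conjecture, posed by Pardon [Par82] for $A=R$, asserts that (1) is exact. Exactness at $W_\varepsilon(A)$ says that a Witt class is determined by its generic fibre. Exactness at $W_\varepsilon(A_K)$, or *purity*, says that a class without residues comes from $R$.

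The conjecture is known when $R$ contains a field [Gil13] or is geometrically regular over a discrete valuation ring [GP22]. For other rings, such as the local ring at the origin of $\mathbb Z_{(p)}[x_1,\dots,x_d]/(p-x_1\cdots x_d)$, it was known in low dimensions:

- when $\dim R\le2$, or when $\dim R\le4$ and $A$ has odd index [BFP22];
- when $\dim R\le3$, the index is at most $2$ and $\sigma$ is of the first kind [Fir21].

Very recently, Tursunbaev [Tur26] proved exactness at the first term for $A=R$.

Our main result, Theorem 9.2, is that (1) is exact for all $R$, $(A,\sigma)$ and $\varepsilon$. Corollary 10.1 gives the consequence for algebras with involution.

One might hope to pass to a well-behaved alteration of $\operatorname{Spec}R$ and return by a transfer. Witt groups do not allow this, because their transfers are twisted by the relative canonical bundle. For $A=R$ the twist can be removed by filtering by powers of the fundamental ideal, whose graded pieces are Galois cohomology groups. No such description is available for general $A$.

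We therefore use alterations only with constant coefficients, in Sections 3–6. The outcome is a vanishing theorem for the Witt cohomology of smooth projective $R$-schemes. In Sections 7 and 8 we show that the stack of hermitian forms over $A$ can be built from such schemes. The vanishing theorem then forces the connective $L$-theory of $A$ to be a retract of a theory having the properties we need.

**Remark 1.1.** Several ideas are borrowed. The blow-up construction in Proposition 5.1 is that of [Tur26, Lemma 2.1], which develops work of Panin and Pimenov [PP10]; we carry a cohomology class along with it. Related moving arguments appear in [KV24] and [Laz26, Thm. 3.1]. The use of odd-degree alterations is Gabber's, and the passage from cohomology to Witt groups follows Jacobson [Jac17, Jac18]. Morel [Mor05] first deduced properties of homotopy sheaves from a connectivity theorem. The final limit argument is modelled on [Pan03].

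**Remark 1.2.** Gersten's original conjecture, for algebraic $K$-theory, fails for some ramified regular local rings [Fel26, OAI26], so the theorem is not an instance of a principle valid for all cohomology theories. We do not treat involutions of the centre with a proper nonempty fixed locus, or rings in which $2$ is not a unit.

## 2. Preliminaries

### 2.1 Conventions

Until Theorem 9.2, schemes are separated and of finite type over a localization of a finitely generated $\mathbb Z[1/2]$-algebra. Henselizations and valuation rings occur only as limits. A *semilocal scheme* is the spectrum of a semilocal domain.

Sheaves and their cohomology are taken in the Nisnevich topology unless we say otherwise. The notation $H^q(S)$, with no coefficients, means $H^q_{\text{ét}}(S,\mathbb Z/2)$, and $\mathcal H^q$ is the associated sheaf. A *symbol* $\{a_1,\dots,a_q\}$ is a cup product of Kummer classes. We use the Milnor conjectures [Voe03, OVV07] freely.

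On a regular scheme, a section of $\mathcal H^q$ that vanishes at the generic points is zero. Indeed, for a henselian regular local ring $O$, specialization along a regular system of parameters shows that $H^q(O)\to H^q(\operatorname{Frac}O)$ is injective.

An *alteration* is a projective, surjective, generically finite morphism of integral schemes **of odd degree**.

**Fact 1** (Gabber; [IT14, Thms. 2.1, 2.4]). If $Y$ is integral and $Z\subsetneq Y$ is closed, there is an alteration $Y'\to Y$ with $Y'$ regular such that the preimage of $Z$ lies in a strict normal crossings divisor.

### 2.2 Cycle complexes

For regular $S$, let $C(S,q)$ be the complex with terms
$$C^j(S,q)=\bigoplus_{x\in S^{(j)}}H^{q-j}(\kappa(x)),$$
and write $\mathrm{Ch}^j(S,q)$ for its cohomology. We use the formalism of [Ros96], which is developed over general bases in [DFJ22].

**Fact 2.** These groups have flat pullbacks, projective pushforwards and localization sequences. By absolute purity, they form the $E_2$-page of the coniveau spectral sequence $\mathrm{Ch}^j(S,q)\Rightarrow H^{j+q}(S)$ [Fuj02, JSS14].

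**Fact 3.** The $C^j(-,q)$ are acyclic sheaves, and together they form a complex of $\mathcal H^*$-modules. A class $\beta\in H^j(S,\mathcal H^q)$ therefore acts by an operator $\beta\cap-$, which satisfies the projection formula. The map $\beta\mapsto\beta\cap[S]$ is induced by $\mathcal H^q\to C^0(-,q)$.

**Fact 4.** A quasi-projective morphism $f$ of regular schemes has a functorial Gysin pullback $f^*$, compatible with supports and with flat pullback. If $f$ is an alteration, then $f_*f^*=\mathrm{id}$.

The last assertion can be checked at the generic points of the support of a cocycle. There it is the conservation of number $f_*f^*[x]=\deg(f)[x]$.

### 2.3 Generic members

Suppose $X$ is semilocal. Let $X(t)$ be the semilocalization of $\mathbb A^n_X$ at the generic points of its closed fibres. If $f_1,\dots,f_n$ generate a line bundle on a projective $X$-scheme $Y$, the *generic member* is the zero scheme of $\sum t_if_i$ in $Y_{X(t)}$. Before localization it is locally an affine space over $Y$, so it is a regular divisor if $Y$ is regular. Intersecting with it lowers the dimension of every nonempty closed subset of a closed fibre of $Y$.

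**Lemma 2.1.** *If $X$ is regular and semilocal and $P\to X$ is smooth and projective, then $\mathrm{Ch}^j(P,q)\to\mathrm{Ch}^j(P_{X(t)},q)$ is injective.*

*Proof.* A class in the kernel vanishes over a principal open $\Omega\subseteq\mathbb A^n_X$ that meets every closed fibre. There is a finite étale $X'\to X$ of odd degree whose residue fields are so large that $\Omega$ has an $X'$-point. Pull back along this point and push forward to $P$. ∎

## 3. Symbols over valuation rings

**Proposition 3.1.** *Suppose $O$ is a valuation ring of finite rank in which $2$ is a unit, with fraction field $K$. Then $H^j(O,\mathcal H^q)=0$ for $j>0$, and $H^0(O,\mathcal H^q)$ maps isomorphically onto the subgroup of $H^q(K)$ generated by symbols of units of $O$.*

*Proof.* We use induction on the rank, starting from fields. Let $v$ be the valuation, $\mathfrak m$ the maximal ideal, $\kappa$ the residue field and $\mathfrak q$ the largest nonmaximal prime. Let $k$ be the fraction field of the henselization of $O/\mathfrak q$.

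The rings $O^h$ and $(O^h)_{\mathfrak q}$ are henselian, with residue fields $\kappa$ and $k$. Mayer–Vietoris gives the vanishing for $j\ge2$ and an exact sequence
$$0\to H^0(O,\mathcal H^q)\to H^0(O_{\mathfrak q},\mathcal H^q)\oplus H^q(\kappa)\to H^q(k)\to H^1(O,\mathcal H^q)\to0.$$

Since $O/\mathfrak q$ has rank one, its fraction field is dense in $k$. Hence $H^*(k)$ is the quotient of the mod $2$ tensor algebra on $O_{\mathfrak q}^\times$ by the Steinberg relations and the elements of $1+\mathfrak m$. In particular $H^1(O,\mathcal H^q)=0$. As $H^q(\kappa)\to H^q(k)$ is injective, we also have
$$H^0(O,\mathcal H^q)\subseteq H^0(O_{\mathfrak q},\mathcal H^q)\subseteq H^q(K).$$

Let $x\in H^0(O,\mathcal H^q)$. After subtracting symbols of units, we may assume that $x$ vanishes in $H^q(\kappa)$, and so in $H^q(k)$. By induction and the presentation above, $x$ is a sum of symbols $\{1-y,a_2,\dots,a_q\}$ with $0\ne y\in\mathfrak m$ and $a_i\in O_{\mathfrak q}^\times$. Each $|v(a_i)|$ is then bounded by a multiple of $v(y)$.

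We show that any symbol with this last property is a symbol of units. Since $\{1-y,y\}=0$, we may multiply the $a_i$ by powers of $y$ to arrange $0\le v(a_i)<v(y)$. If some $a_i$ is not a unit, let $a$ be one of largest value and put $y'=a+y-ay$. Then $v(y')=v(a)$ and $1-y'=(1-y)(1-a)$, so that
$$\{1-y,a\}=\{1-y',a\}=\{1-y',a/y'\}.$$
The resulting symbol has the same property and fewer nonunit entries. ∎

## 4. Smooth models

A *model in degree $(j,q)$* consists of:

- a smooth projective $\mathbb Z[1/2]$-scheme $M$ of pure relative dimension;
- closed subsets $Z_0\subseteq Z_1\subseteq M$, of codimension at least $j+1$ and $j$, respectively, in every fibre over $\mathbb Z[1/2]$;
- a class $\gamma\in H^j(M\setminus Z_0,\mathcal H^q)$ that vanishes on $M\setminus Z_1$.

**Proposition 4.1.** *Suppose $Y$ is integral and projective over an affine scheme, $j\ge1$, and $\beta\in H^j(Y,\mathcal H^q)$. There exist an alteration $g:Y'\to Y$ with $Y'$ regular, a model in degree $(j,q)$, and a morphism $\varphi:Y'\to M\setminus Z_0$ such that $\varphi^*\gamma=g^*\beta$.*

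*Proof.* **Step 1: reduction to a finite space.** Let $K$ be the function field of $Y$. The limit $\mathcal Y$ of all blow-ups $Y_\lambda$ of $Y$ is a spectral space whose local rings are valuation rings of $K$. By continuity and Proposition 3.1,
$$\operatorname{colim}H^j(Y_\lambda,\mathcal H^q)=H^j(\mathcal Y,\mathcal F).\tag{2}$$
Here $\mathcal F$ is the subsheaf of the constant sheaf $H^q(K)$ generated by symbols on the open sets where their entries are units.

Cohomology of spectral spaces commutes with filtered colimits of sheaves and cofiltered limits of spaces. We can therefore choose finitely many quasi-compact open sets $U_k$, and symbols $x_k=\{u_{k1},\dots,u_{kq}\}$ whose entries are units on $U_k$, with the following property. The image of $\beta$ comes from the finite quotient of $\mathcal Y$ defined by the $U_k$, with coefficients in the subsheaf generated by the $x_k$. We allow $x_k=\{1,\dots,1\}$.

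Blow up so that the $U_k$ are complements of Cartier divisors, and apply Fact 1. We obtain a regular alteration $Y_1$, with function field $K_1$, and a strict normal crossings divisor $D_1+\dots+D_n$. The preimage of $U_k$ is the complement of $\bigcup_{i\in J_k}D_i$ for some set $J_k$, and
$$\operatorname{div}u_{kl}=\sum_{i\in J_k}n_{kli}D_i.$$

Let $\mathcal N$ be the set of all $I\subseteq\{1,\dots,n\}$ with $\bigcap_{i\in I}D_i\neq\emptyset$. Declare a family to be open if it is closed under taking subsets. Every $I\in\mathcal N$ is exactly the set of components through some point, so the map from $Y_1$ to our finite quotient factors through $\mathcal N$. Thus the image of $\beta$ in the group (2) for $Y_1$ comes from a class
$$\theta\in H^j(\mathcal N,F).$$
Here $F$ is the subsheaf of the constant sheaf $H^q(K_1)$ generated by the $x_k$ on the open sets $\{I:I\cap J_k=\emptyset\}$.

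**Step 2: a space on which the relations hold.** Choose an invertible subsheaf $\mathcal L\subset K_1$ so ample that $\mathcal L$ and each $\mathcal L(-D_i)$ are generated by finitely many nonzero sections, $\xi_\alpha$ and $\eta_{i\alpha}$ respectively.

Let $a_1,\dots,a_m\in K_1^\times$ be a list that contains the $u_{kl}$, $\xi_\alpha$ and $\eta_{i\alpha}$, and then ends with $b$ pairs $c_\nu,1-c_\nu$. Repetitions are allowed. Make the list so long that every linear relation among the $x_k$ follows from the Steinberg relations $c_\nu\otimes(1-c_\nu)$, in the tensor algebra on the span of the list in $K_1^\times/K_1^{\times2}$.

Let $\mathbb T=\mathbb G_m^m$ be the torus of $\Pi=(\mathbb P^1)^{m-2b}\times(\mathbb P^2)^b$. Let $L\subseteq\Pi$ be the product of the factors $\mathbb P^1$ with the $b$ lines $c+c'=1$. It is transverse to the orbits, so the action map $\mathbb T\times L\to\Pi$ is smooth.

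Put $\Lambda=\{n\in\mathbb Z^m:a^n\in K_1^{\times2}\}$, and let $\mathbb T'\to\mathbb T$ be the étale isogeny with character group $\frac12\Lambda$. The point $(a_1,\dots,a_m)$ lifts to $\mathbb T'(K_1)$. We denote the coordinate characters by the same letters as their values at this point. Characters in $\Lambda$ are squares on $\mathbb T'$, so all linear relations among the $x_k$ hold at the generic points of $\mathbb T'\times_\Pi L$.

**Step 3: compactification.** Regard characters as linear functions on the cocharacter space, and define
$$h_i=\min_\alpha\eta_{i\alpha}-\min_\alpha\xi_\alpha,\qquad e_{kl}=u_{kl}-\sum_{i\in J_k}n_{kli}h_i.$$
Choose a smooth projective fan $\Delta$ for $\mathbb T'$ that refines the fan of $\Pi$. We require that on each cone all these minima are linear and none of the $h_i$ or $e_{kl}$ changes sign. Let $V$ be its toric variety, and put $M=V\times_\Pi L$.

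As in [Tev07], the action map $\mathbb T'\times M\to V$ is a base change of $\mathbb T'\times L\to\Pi$, and so is smooth. Hence $M$ is smooth and projective. The stratum of $M$ belonging to a cone $\tau$ has codimension $\dim\tau$ in every fibre that it meets.

Our $K_1$-point extends to a morphism $\varphi:Y_2\to M$ from a blow-up of $Y_1$. The functions $h_i$ and $e_{kl}$ define Cartier divisors on $V$, which pull back to $D_i$ and $0$. Let $\Delta^\circ$ be the subfan of cones $\tau$ such that

- all $h_i\ge0$ and all $e_{kl}=0$ on $\tau$;
- the set $I(\tau)=\{i:h_i|_\tau\ne0\}$ belongs to $\mathcal N$.

If $\varphi(y)$ lies in the stratum of $\tau$, the sign condition shows that $\tau\in\Delta^\circ$ and $I(\tau)=\{i:y\in D_i\}$.

**Step 4: the class.** Give $\Delta$ the topology whose open sets are the subfans. Pull $F$ back along $I:\Delta^\circ\to\mathcal N$ and extend by zero to a sheaf $F'$ on $\Delta$.

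If $\tau\in\Delta^\circ$ and $I(\tau)\cap J_k=\emptyset$, then the characters $u_{kl}$ are units on the chart of $\tau$. Since $\mathcal H^q$ embeds in its generic stalks, Step 2 gives a morphism from the pullback of $F'$ to $\mathcal H^q$ on $M$.

Let $\Delta^{\le a}$ be the subfan of cones of dimension at most $a$. It has Krull dimension at most $a$, so its cohomology, with or without supports, vanishes above degree $a$. By excision, the pullback of $\theta$ extends from $\Delta^\circ$ to $\Delta^\circ\cup\Delta^{\le j}$. The extension vanishes on $\Delta^{\le j-1}$.

Let $M\setminus Z_0$ and $M\setminus Z_1$ be the preimages of these last two subfans, and let $\gamma$ be the image of the extension. This is a model. Both $\varphi^*\gamma$ and $\beta$ give the image of $\theta$ in the group (2) for $Y_1$, so they agree on some blow-up of $Y_2$. A further application of Fact 1 finishes the proof. ∎

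## 5. A vanishing theorem

In this section $X$ is regular and semilocal, and $P\to X$ is smooth and projective of relative dimension $e$.

**Proposition 5.1.** *Suppose $Y$ is regular and $g:Y\to P$ is projective of virtual relative dimension $0$. Suppose given a model in degree $(j,q)$ with $j>e$, and a morphism $\varphi:Y\to M\setminus Z_0$. Then*
$$g_*(\varphi^*\gamma\cap[Y])=0\quad\text{in }\mathrm{Ch}^j(P,q).$$

*Proof.* Let $\delta$ be the largest dimension of a closed fibre of $\varphi^{-1}(Z_1)\to X$. If these fibres are empty, then $\varphi^{-1}(Z_1)$ is empty by properness, and $\varphi^*\gamma=0$. We use induction on $\delta\ge0$. By Lemma 2.1, we may replace $X$ by $X(t)$ at will.

Embed $Y$ in $Q=M\times P\times\mathbb P^N$ using $\varphi$, $g$ and a projective embedding. This is a regular embedding whose codimension $r$ is the relative dimension of $Q$ over $P$. We may assume $r\ge2$.

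Let $B$ be the blow-up of $Q$ along $Y$, with exceptional divisor $E$. Choose a very ample $\mathcal L$ on $Q$ such that $\mathcal M=\mathcal L(-E)$ is very ample on $B$. Let $C\subseteq B$ be the intersection of $r-1$ generic members of $\mathcal M$. It is regular, of virtual relative dimension $1$ over $P$.

The preimage of $Z_0$ in $B$ misses $E$, so its closed fibres have dimension at most $r+e-j-1\le r-2$. They are therefore missed by $C$. By properness we obtain a morphism $\psi:C\to M\setminus Z_0$.

The closed fibres of the preimage of $Z_1$ in $B$ have dimension at most
$$\max(\delta+r-1,\ r+e-j)=\delta+r-1.$$
Those of $\psi^{-1}(Z_1)$ thus have dimension at most $\delta$.

Let $Y_0=C\cap E$, and let $Y_1$ and $Y_2$ be generic members of $\mathcal L$ and $\mathcal M$ on $C$. Then
$$[Y_0]=[Y_1]-[Y_2]\quad\text{in }\mathrm{Ch}^1(C,1).$$
Apply $\psi^*\gamma\cap-$ and push forward to $P$. The sheaf $\mathcal M$ restricts to $\mathcal O(1)$ on the fibres $\mathbb P^{r-1}$ of $E\to Y$, so $[Y_0]$ pushes forward to $[Y]$. The left side therefore gives $g_*(\varphi^*\gamma\cap[Y])$. The schemes $Y_1$ and $Y_2$ satisfy the hypotheses with a smaller $\delta$, so the right side gives $0$. ∎

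**Theorem 5.2.** *For all $X$ and $P$ as above, $\mathrm{Ch}^j(P,q)=0$ whenever $j>e$. On every regular scheme, $C(-,q)$ is a resolution of $\mathcal H^q$.*

*Proof.* We use induction on $q$, the cases $q\le0$ being clear. By the inductive hypothesis and the coniveau spectral sequence, $H^b(O)=\mathrm{Ch}^0(O,b)$ for every regular local ring $O$ and every $b\le q$.

Suppose $O$ is moreover henselian and $t_1,\dots,t_k$ is part of a regular system of parameters. Put $O_k=O[1/t_1\cdots t_k]$. We claim that for $b\le q$:

- $\mathrm{Ch}^j(O,b)\to\mathrm{Ch}^j(O_k,b)$ is bijective for $j\ge1$;
- $\mathrm{Ch}^0(O_k,b)$ is generated by products of the $\{t_i\}$ with elements of $H^*(O)$.

Use induction on $k$ and the localization sequence for $\bar O_{k-1}$, where $\bar O=O/t_k$. The groups $\mathrm{Ch}^j(\bar O_{k-1},b-1)$ vanish for $j\geq1$. The residue map onto $\mathrm{Ch}^0(\bar O_{k-1},b-1)$ is surjective, because the generators lift along $H^*(O)\cong H^*(\bar O)$ and can be multiplied by $\{t_k\}$. This proves the claim.

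Now suppose $c\ge1$ is minimal such that $\mathrm{Ch}^c(X,q)$ contains a nonzero class $\alpha$ for some regular semilocal $X$. Choose an alteration $f:Y\to X$ with $Y$ regular, such that $f^*\alpha$ vanishes outside a strict normal crossings divisor. By the claim, $f^*\alpha$ vanishes on every henselian local ring of $Y$.

By minimality, the cohomology sheaves of $C(-,q)$ vanish in degrees $1,\dots,c-1$. Hence $f^*\alpha=\beta\cap[Y]$ for some $\beta\in H^c(Y,\mathcal H^q)$. Proposition 4.1, the projection formula and Proposition 5.1 with $P=X$ give
$$\alpha=f_*f^*\alpha=(fg)_*(\varphi^*\gamma\cap[Y'])=0,$$
a contradiction.

Thus $C(-,q)$ resolves $\mathcal H^q$. Every class in $\mathrm{Ch}^j(P,q)$ is therefore of the form $\beta\cap[P]$. For $j>e$, it vanishes by Propositions 4.1 and 5.1, applied to each component of $P$. ∎

## 6. Witt sheaves

Write $\mathbf W$ for the sheaf of Witt rings of quadratic forms. The Gersten–Witt complex of a regular scheme $S$ is filtered by subcomplexes $C(S,I^q)$ with terms $\bigoplus I^{q-j}(\kappa(x))$. The graded pieces are the complexes $C(S,q)$ [Gil07b]. Let $\rho:S_r\to S$ be the support map of the real spectrum.

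**Fact 5** ([Sch95], [Jac17, §§5, 8]). The residue fields of $S$ have bounded virtual $2$-cohomological dimension. For large $q$, the normalized signatures consequently identify $C(S,I^q)$ with a flasque resolution of the Zariski sheaf $\rho_*\mathbb Z$.

**Fact 6** ([Sch94, §§16, 19]). The functor $\rho_*$ is exact. The real spectrum of a semilocal ring has no higher sheaf cohomology. Proper base change holds for real spectra.

**Proposition 6.1.**

1. *On regular schemes, the Gersten–Witt complex of quadratic forms resolves $\mathbf W$, and $H^*(-,\mathbf W)$ is $\mathbb A^1$-invariant. The sheaves of shifted Witt groups vanish in degrees not divisible by $4$.*
2. *Suppose $Z\subseteq S$ are regular and $Z$ is defined by a regular sequence $y_1,\dots,y_d$. The local cohomology sheaves of $\mathbf W$ along $Z$ vanish outside degree $d$. In degree $d$ the sheaf is a free $\mathbf W_Z$-module on the Koszul class $\partial\langle y_1\rangle\cup\dots\cup\partial\langle y_d\rangle$.*
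3. *Suppose $X$ and $P$ are as in Section 5, and $\mathcal W$ is a $\mathbf W$-module on $P$ that is Zariski-locally free of rank $1$. Then $H^j(P,\mathcal W)=0$ for $j>e$.*

*Proof.* By Fact 5, Theorem 5.2 and descending induction on $q$, each $C(-,I^q)$ is exact in positive degrees on regular local rings. The spectral sequence of [BW02] then degenerates for these rings. This gives the resolution and the assertion about shifted Witt groups. Homotopy invariance reduces, on filtering by codimension in the base, to Milnor's exact sequence for the Witt group of $k(t)$. Part 2 is dévissage for the resolution.

For part 3, let $\mathbf I^q$ be the sheaf resolved by $C(-,I^q)$. The ring $\mathbf W$ acts on $\mathbf I^q/\mathbf I^{q+1}=\mathcal H^q$ through the rank mod $2$. The filtration of $\mathcal W$ by the sheaves $\mathbf I^q\otimes_{\mathbf W}\mathcal W$ therefore has graded pieces $\mathcal H^q$. These have no cohomology above degree $e$, by Theorem 5.2.

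The Zariski and Nisnevich cohomology of $\mathbf I^q\otimes\mathcal W$ agree, because this sheaf locally has a resolution that is acyclic for both topologies. For large $q$ it is $\rho_*$ of a local system of rank $1$, so its cohomology is computed on $P_r$. The fibres of $P_r\to X_r$ have cohomological dimension at most $e$, and Fact 6 gives the vanishing. ∎

Parts 1 and 2 imply that
$$H^j(S\times\mathbb G_m,\mathbf W)=H^j(S,\mathbf W)\oplus b\cdot H^j(S,\mathbf W),\qquad b=\langle t\rangle-\langle1\rangle.\tag{3}$$

## 7. Motivic modules

Fix a regular semilocal scheme $X$ and an Azumaya algebra with involution $(A,\sigma)$ over it. Let $\mathrm{Reg}$ be the category of all regular $X$-schemes. From now on, a sheaf is a sheaf of spectra on $\mathrm{Reg}$, and abelian sheaves are regarded as Eilenberg–MacLane spectra. Colimits of sheaves are computed sectionwise. Descent spectral sequences converge, since every object has finite cohomological dimension. For $Z\subseteq S$ closed, $E_Z(S)$ denotes the fibre of $E(S)\to E(S\setminus Z)$.

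Let $\mathbf L(S)$ be the $L$-theory spectrum of perfect complexes on $S$. Let $\mathbf L_\varepsilon(S)$ be that of perfect $A_S$-modules, with the $\varepsilon$-hermitian duality. For the following we refer to [Bal05, Schl17, CHN24] and [Gil07a, Gil09].

**Fact 7.** $\mathbf L$ is a sheaf of commutative ring spectra, and $\mathbf L_\varepsilon$ is a sheaf of $\mathbf L$-modules with $\Sigma^2\mathbf L_{-\varepsilon}\simeq\mathbf L_\varepsilon$. The homotopy groups are the shifted Witt groups. They commute with filtered colimits of rings, and $\pi_0\mathbf L_\varepsilon(S)=W_\varepsilon(A_S)$ for affine $S$. The Gersten–Witt complex is the row of the coniveau spectral sequence with terms $\bigoplus_{x\in S^{(p)}}\pi_{-p}(\mathbf L_\varepsilon)_x(\mathcal O_{S,x})$.

**Fact 8.** $\mathbf L_\varepsilon$ is $\mathbb A^1$-invariant, and multiplication by $b$ is an equivalence $\mathbf L_\varepsilon\to\Omega_{\mathbb G_m}\mathbf L_\varepsilon$.

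The odd homotopy sheaves of $\mathbf L_\varepsilon$ vanish, by the argument of [BP05]. Over a henselian local ring $A$ is semiperfect, so a symmetric complex may be replaced by a minimal one. The form is then an isomorphism of complexes, and in odd degree a brutal truncation is a Lagrangian.

Let $\ell=\tau_{\ge0}\mathbf L$ be the connective cover in sheaves. Its homotopy sheaves are copies of $\mathbf W$ in degrees $0,4,8,\dots$. Call an $\ell$-module *motivic* if it has the two properties in Fact 8. By Proposition 6.1 and (3), $\ell$ itself is motivic.

The motivic modules form a symmetric monoidal localization $\mathcal D$ of the category of $\ell$-modules. It is closed under colimits and has unit $\ell$. Write $[E]$ for the localization of $\ell\otimes E$, and $[U]=[\Sigma^\infty U_+]$ for a scheme or stack $U$.

In $\mathcal D$, the class $b$ identifies the pointed scheme $\mathbb G_m$ with the unit. The functor $[-]$ on smooth $X$-schemes therefore extends to a symmetric monoidal, colimit-preserving functor $\mathrm{SH}(X)\to\mathcal D$ [Rob15]. In particular, homotopy purity [MV99] and Atiyah duality [Hoy17] hold in $\mathcal D$.

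Let $\mathcal G\subseteq\mathcal D$ be the smallest full subcategory that is closed under colimits and extensions and contains
$$\Sigma^{-\operatorname{rk}V}[\operatorname{Th}_P(V)]$$
for every vector bundle $V$ on every smooth projective $X$-scheme $P$. It is closed under tensor products.

Suppose $S\in\mathrm{Reg}$ is local, with closed point $x$, residue field $\kappa$ and regular system of parameters $t_1,\dots,t_d$. The deformation space
$$D=\operatorname{Spec}\mathcal O(S)[s,y_1,\dots,y_d]/(sy_i-t_i)$$
is regular, and the $y_i$ define the subscheme $Z=\operatorname{Spec}\kappa[s]$. For any sheaf $E$, restriction to $s=1$ and $s=0$ gives maps
$$E_x(S)\longleftarrow E_Z(D)\longrightarrow E_0(\mathbb A^d_\kappa).\tag{4}$$

We say a sheaf $E$ is *good* if

- (a) $E$ is connective, and $E(S)$ is connective for every semilocal $S\in\mathrm{Reg}$;
- (b) both maps in (4) are equivalences for every local $S\in\mathrm{Reg}$.

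Good sheaves are closed under colimits, extensions and retracts. The definition makes no reference to a module structure.

**Proposition 7.1.** *Every object of $\mathcal G$ is good.*

*Proof.* It suffices to treat a generator, with $P$ of relative dimension $e$. By Atiyah duality, its value on $S$ is naturally $R\Gamma(P_S,\ell')$, where $\ell'$ is a sheaf of $\ell$-modules on regular $P$-schemes. This sheaf is the twist of $\Sigma^{-\operatorname{rk}V}\ell$ by $V\oplus T_{P/X}$, so Zariski-locally on $P$ it is equivalent to $\Sigma^e\ell$. Its homotopy sheaves lie in degrees at least $e$, and the nonzero ones are Zariski-locally free $\mathbf W$-modules $\mathcal W$ of rank $1$.

Proposition 6.1(3) shows that $R\Gamma(P_S,\ell')$ is connective for semilocal $S$. Passing to stalks gives the rest of (a).

It is enough to check (b) for $R\Gamma(P_{(-)},\mathcal W)$. The Koszul class of the $y_i$ restricts to the Koszul classes at $s=1$ and $s=0$. By Proposition 6.1(2), the maps (4) become, up to a shift, the two restrictions
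$$R\Gamma(P_\kappa\times\mathbb A^1,\mathcal W)\to R\Gamma(P_\kappa,\mathcal W).$$
These are equivalences by homotopy invariance. ∎

## 8. The stack of hermitian forms

Let $\mathrm{Proj}$ be the stack of locally projective $A$-modules of finite type. Let $\mathrm{Herm}$ be the stack of such modules with a unimodular $\varepsilon$-hermitian form.

Suppose $M$ is such a module over a connected scheme $P$. Write $\mathrm{Fm}(M)$ for the vector bundle of $\varepsilon$-hermitian forms on $M$, and $\mathrm{Fm}^\circ(M)$ for the open subscheme of unimodular forms. Étale-locally, $\mathrm{Fm}(M)$ is a space of symmetric matrices, of alternating matrices, or of all matrices. If $\mathrm{Fm}^\circ(M)$ is nonempty, these matrices are square, and of even size in the alternating case. We call their size the *rank* of $M$.

**Lemma 8.1.** *If $P$ is smooth and projective over $X$ and $V$ is a vector bundle on $P$, then $[\operatorname{Th}_{\mathrm{Fm}^\circ(M)}(V)]\in\Sigma^{\operatorname{rk}V}\mathcal G$.*

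*Proof.* We may assume $\mathrm{Fm}^\circ(M)\neq\emptyset$, and use induction on the rank $n$ of $M$. For $n=0$ we have a generator.

Let $U_k\subseteq\mathrm{Fm}(M)$ be the open subscheme of forms of corank at most $k$. Then $U_n$ is a vector bundle over $P$, and $U_0=\mathrm{Fm}^\circ(M)$. Suppose $k>0$, with $k$ even in the alternating case; the remaining strata are empty.

Let $P_k$ be the scheme of direct summands $N\subseteq M$ of rank $k$. It is smooth and projective over $P$. The stratum $U_k\setminus U_{k-1}$ is the smooth scheme $\mathrm{Fm}^\circ(M/N)$ over $P_k$, with normal bundle $\mathrm{Fm}(N)$. These assertions can be checked étale-locally, where they are the usual descriptions of matrices of fixed rank. Homotopy purity gives a cofibre sequence
$$[\operatorname{Th}_{U_{k-1}}(V)]\to[\operatorname{Th}_{U_k}(V)]\to[\operatorname{Th}_{\mathrm{Fm}^\circ(M/N)}(V\oplus\mathrm{Fm}(N))].$$

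The bundle $\mathrm{Fm}(N)$ has positive rank, so by induction the last term lies in $\Sigma^{\operatorname{rk}V+1}\mathcal G$. The first term is an extension of the second by the desuspension of the last. Descending induction on $k$ proves the lemma. ∎

**Proposition 8.2.** *Let $G_\varepsilon=\tau_{\ge0}\mathbf L_\varepsilon$. Then $[G_\varepsilon]\in\mathcal G$.*

*Proof.* Let $\mathrm{Gr}_n$ be the smooth projective $X$-scheme of direct summands of $A^n$. The fibre of $\operatorname{colim}\mathrm{Gr}_n\to\mathrm{Proj}$ over a module $M$ on an affine scheme is the ind-scheme of split injections $M\to A^\infty$. This is $\mathbb A^1$-contractible, as in [MV99, §4]: a linear homotopy first shifts the coordinates, and a second one moves to a fixed injection.

Thus $[\mathrm{Proj}]=\operatorname{colim}[\mathrm{Gr}_n]$. By base change, $[\mathrm{Herm}]$ is the colimit of the $[\mathrm{Fm}^\circ(M)]$ for the tautological modules on the $\mathrm{Gr}_n$. Both lie in $\mathcal G$, by Lemma 8.1.

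The presheaves of spaces $\mathcal U$ with $[\mathcal U]\in\mathcal G$ are closed under colimits and finite products. They are therefore closed under the free $E_\infty$-monoid functor
$$\Phi(\mathcal U)=\coprod_k(\mathcal U^k)_{h\mathfrak S_k},$$
where the homotopy orbits are ordinary colimits of presheaves. The group completion of an $E_\infty$-monoid $\mathcal U$, regarded as a spectrum, is the colimit of its bar resolution, whose terms are $\Sigma^\infty_+\Phi^n(\mathcal U)$. It follows that $[\mathrm{Proj}^{\mathrm{gp}}]$ and $[\mathrm{Herm}^{\mathrm{gp}}]$ lie in $\mathcal G$.

On affine schemes, these group completions are the connective $K$-theory and connective Grothendieck–Witt theory of $A$ [Schl17, Appendix A]. The cofibre sequence $K_{hC_2}\to GW\to L$ of [Schl17, Thm. 7.6] has a connective first term. After taking connective covers and sheafifying, it gives a cofibre sequence
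$$(\mathrm{Proj}^{\mathrm{gp}})_{hC_2}\to\mathrm{Herm}^{\mathrm{gp}}\to G_\varepsilon.$$
Hence $[G_\varepsilon]\in\mathcal G$. ∎

## 9. The Gersten–Witt complex is exact

**Theorem 9.1.** *Suppose $R$ is a regular semilocal domain essentially of finite type over $\mathbb Z[1/2]$. For every Azumaya algebra with involution over $R$, the complex* (1) *is exact.*

*Proof.* Take $X=\operatorname{Spec}R$. Since $\mathbf L_\varepsilon$ is a motivic $\ell$-module, the canonical map $G_\varepsilon\to\mathbf L_\varepsilon$ factors as
$$G_\varepsilon\to[G_\varepsilon]\to\mathbf L_\varepsilon.$$
By Propositions 8.2 and 7.1, the middle term is good. In particular it is connective, so the second map lifts to the connective cover $G_\varepsilon$. The composite $G_\varepsilon\to[G_\varepsilon]\to G_\varepsilon$ lifts the canonical map, and is therefore the identity. Thus $G_\varepsilon$ is a retract of a good sheaf, and is good.

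Let $F_\varepsilon$ be the sheaf $\pi_0\mathbf L_\varepsilon$. The odd homotopy sheaves vanish, so $F_\varepsilon$ is the cofibre of $\Sigma^2G_{-\varepsilon}\to G_\varepsilon$. Hence it is also good. Property (a) gives
$$H^j(X,F_\varepsilon)=0\quad\text{for }j>0.\tag{5}$$

Suppose $x\in X$ has codimension $p$. Property (b) identifies the local cohomology of $F_\varepsilon$ at $x$ with its local cohomology at the origin of $\mathbb A^p_{\kappa(x)}$. Over a field, the Gersten–Witt complex resolves $F_\varepsilon$ [Gil13, GP22]. Therefore
$$H^j_x(\mathcal O_{X,x},F_\varepsilon)=0\quad\text{for }j\ne p.\tag{6}$$

Every homotopy sheaf of $\mathbf L_\varepsilon$ is $0$ or $F_{\pm\varepsilon}$, and so satisfies (5) and (6). By (6), the maps $\mathbf L_\varepsilon\leftarrow G_\varepsilon\to F_\varepsilon$ induce isomorphisms on $\pi_{-p}$ of sections supported at $x$. They thus identify the unaugmented Gersten–Witt complex with the only nonzero row of the coniveau spectral sequence of $F_\varepsilon$. That row computes $H^*(X,F_\varepsilon)$, which vanishes in positive degrees by (5). Finally, (5) and the descent spectral sequence give $H^0(X,F_\varepsilon)=W_\varepsilon(A)$. ∎

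We now drop the finiteness conventions.

**Theorem 9.2.** *Suppose $R$ is a regular local ring in which $2$ is a unit, $(A,\sigma)$ is an Azumaya algebra with involution over $R$, and $\varepsilon=\pm1$. Then the Gersten–Witt complex* (1) *is exact.*

*Proof.* We repeat the last paragraph of the previous proof with the Zariski homotopy sheaves $F$ of $\mathbf L_\varepsilon$. Since $R$ is local, (5) is automatic. It remains to prove (6). After localizing, we may assume $x$ is the closed point.

By [Pop19, Thms. 1.3, 3.8], $R$ is a filtered colimit of regular local rings $R_i$ essentially of finite type over $\mathbb Z$. We may assume the maps are local, so that $2\in R_i^\times$. We may also assume that $(A,\sigma)$ and a regular system of parameters $t_1,\dots,t_d$ of $R$ are defined over each $R_i$. The $t_k$ are linearly independent in $\mathfrak m/\mathfrak m^2$, so they form part of a regular system of parameters of $R_i$.

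By Theorem 9.1, each Zariski homotopy sheaf on $\operatorname{Spec}R_i$ is zero or is resolved by a Gersten–Witt complex. By dévissage, the subcomplex supported on $V(t_1,\dots,t_d)$ is the Gersten–Witt complex of the regular local ring $R_i/(t_1,\dots,t_d)$, shifted by $d$. Applying Theorem 9.1 to this ring, we find
$$H^j_{V(t)}(R_i,F)=0\quad\text{for }j\ne d.$$
Zariski cohomology with these supports commutes with the colimit, and (6) follows. ∎

## 10. Extending algebras with involution

**Corollary 10.1.** *Suppose $R$ is a regular local ring in which $2$ is a unit, and $(B,\tau)$ is a simple algebra with involution, of either kind, over its fraction field $K$. Assume that $(B,\tau)$ extends to an Azumaya algebra with involution over $R_{\mathfrak p}$ for each prime $\mathfrak p$ of height $1$. Then there are an Azumaya algebra with involution $(A,\sigma)$ over $R$ and an $\varepsilon$-hermitian form $h$ over $A_K$ such that:*

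1. *$(B,\tau)$ is adjoint to $h$;*
2. *the sum of $h$ and some hyperbolic form extends to a unimodular form over $A$.*

*Proof.* The centre of $B$ extends to a finite étale $R$-algebra, by purity of the branch locus. The Brauer class of $B$ extends over that algebra, by [Čes19]. The extended class is $2$-torsion if $\tau$ is of the first kind, and has trivial corestriction otherwise, since both conditions can be checked over $K$. By [Sal78], it contains an algebra $A$ with an involution $\sigma$ of the same kind as $\tau$. So $\tau$ is adjoint to an $\varepsilon$-hermitian form $h$ over $A_K$.

Over $R_{\mathfrak p}$, the given extension of $(B,\tau)$ is adjoint to a unimodular $\varepsilon$-hermitian form over $A_{\mathfrak p}$. Its generic fibre is similar to $h$. Hence a multiple of $h$ by a power of a generator of $\mathfrak p$ has no residue at $\mathfrak p$. Only finitely many primes require a nontrivial power, and $R$ is factorial, so we may rescale $h$ to have no residues at all.

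By Theorem 9.2, $h$ is Witt equivalent to the generic fibre of a unimodular form $h_0$ over $A$. After adding hyperbolic forms to $h$, and the hyperbolic form on a large free module to $h_0$, the two become isometric over $K$. ∎
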